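\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks=false]{hyperref}

{\theoremstyle{definition}\newtheorem{definition}{Definition}
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\cartan}{\operatorname{Cartan}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
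\newcommand{\actson}{\curvearrowright}
\newcommand{\eps}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}

\begin{document}

\begin{center}
{\boldmath\LARGE\bf II$_1$ factors with a prescribed space \vspace{0.5ex}\\ of Cartan subalgebras}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
Let $G$ be any closed subgroup of $S_\infty$ and $X$ any nonempty standard Borel $G$-space. We construct a full II$_1$ factor $M$ such that $X$ parametrizes all Cartan subalgebras of $M$ up to unitary conjugacy and such that $\Aut M$ permutes them exactly as $G$ permutes $X$. We also construct a full II$_1$ factor for which conjugacy of Cartan subalgebras by an automorphism is a complete orbit equivalence relation. This is the largest possible complexity.
\end{abstract}

\section{Introduction}

To give a Cartan subalgebra of a II$_1$ factor $M$ is to write $M$ as the twisted von Neumann algebra of a countable probability measure preserving (p.m.p.) equivalence relation \cite{FM77}. The basic example is $\rL^\infty(Y) \subset \rL^\infty(Y) \rtimes \Gamma$ for a free ergodic p.m.p.\ action. The set of all Cartan subalgebras of $M$ therefore records how much ergodic theory is lost in the passage to $M$. Deformation/rigidity theory has shown that often nothing is lost. For instance, crossed products by free groups and by nonelementary hyperbolic groups have a single Cartan subalgebra up to unitary conjugacy \cite{OP10,PV14a,PV14b}.

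Much less is known once uniqueness fails, as it first did in \cite{CJ82}. Speelman and Vaes \cite{SV12} showed that conjugacy of Cartan subalgebras by an automorphism can be a complete analytic set. In \cite[Remark 14]{SV12} they asked whether this relation can be universal among the relations classifiable by countable structures, and whether it can escape that class. Spaas \cite{Sp18} showed that it can escape. He also described the Cartan subalgebras of $(\rL^\infty(Y) \rtimes \F_n) \ovt N$ in terms of those of $N$. Krogager and Vaes \cite{KV17} determined the Cartan subalgebras \emph{of group measure space type} for a family of factors. Both \cite{KV17} and \cite{Sp18} point out the absence of factors with several Cartan subalgebras for which all of them can be listed.

In this paper we study the inverse problem: which spaces, with which symmetries, occur as the space of \emph{all} Cartan subalgebras of a II$_1$ factor? We show that every Borel action of a closed subgroup of $S_\infty$ occurs. We also determine how hard the conjugacy problem can be: there is one factor in which it encodes the orbit equivalence relation of every Polish group action. Our factors are full, whereas those of \cite[Theorem 2]{SV12} and the nonclassifiable examples of \cite{Sp18} have property Gamma.

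We attach a crossed product by a free group to a countable graph, in such a way that Cartan subalgebras correspond to certain maximal cliques. The theorem of Popa and Vaes \cite{PV14b} turns an arbitrary Cartan subalgebra into a measurable field of Cartan subalgebras of the hyperfinite II$_1$ factor, much as in \cite{Sp18}. Our main tool, Theorem \ref{thm.gap}, says that spectral gap forces such a field to be constant up to unitary conjugacy. By letting some free generators act through \emph{random} automorphisms, we can then impose invariance under an entire compact group. What remains is linear algebra, governed by commensurability of subgroups as in \cite{SV12}.

\subsection*{Terminology}

All tracial von Neumann algebras have separable predual. A subalgebra $A \subset pMp$ is \emph{regular} if its normalizer generates $pMp$. For abelian $A$ one may equivalently use \emph{normalizing partial isometries}, i.e.\ those $v$ with $v^*v, vv^* \in A$ and $vAv^* = Avv^*$. A \emph{Cartan subalgebra} is a regular maximal abelian subalgebra. Two Cartan subalgebras $A,B$ are \emph{conjugate by a stable automorphism} if $\al(Ap) = Bq$ for nonzero projections $p \in A$, $q \in B$ and an isomorphism $\al : pMp \to qMq$.

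By \cite[Proposition 12]{SV12} and its proof, the Cartan subalgebras of a II$_1$ factor $M$ form a standard Borel space $\cartan(M)$, unitary conjugacy is a Borel relation, and the Polish group $\Aut M$ acts in a Borel way. An orbit equivalence relation of a Borel action of a Polish group is \emph{complete} if every such relation is Borel reducible to it.

We use Popa's intertwining relation \cite[Theorem 2.1 and Corollary 2.3]{Po06b}. For $A \subset pMp$ and $B \subset qMq$, we write $A \prec B$ if there are a $*$-homomorphism $\theta$ from a corner of $A$ to a corner of $B$ and a nonzero partial isometry $v$ with $av = v\theta(a)$. Equivalently, in any group of unitaries generating $A$ there is no sequence $a_n$ with $\|E_B(x a_n y)\|_2 \to 0$ for all $x,y \in M$. We write $A \sim B$ if $A \prec B$ and $B \prec A$. In a II$_1$ factor $M$ the following holds.
\begin{itemize}
\item[(I1)] If $A \prec B$, then $B' \cap qMq \prec A' \cap pMp$ \cite[Lemma 3.5]{Va08}.
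\item[(I2)] If $A \prec B \prec C$ and $B$ is regular, then $A \prec C$ \cite[Lemma 2.4]{DHI19}.
\item[(I3)] Cartan subalgebras with $A \prec B$ are unitarily conjugate \cite[Theorem A.1]{Po06a}.
\item[(I4)] If $M = Q \rtimes \Gamma$ with $Q$ amenable and $\Gamma$ a nonabelian free group, then every regular amenable $A \subset pMp$ satisfies $A \prec Q$ \cite[Theorem 1.4]{PV14b}.
\end{itemize}
Two subgroups are \emph{commensurate} if their intersection has finite index in both. We write $E^{(S)}$ for the direct sum of copies of $E$ indexed by $S$.

\subsection*{Statement of the main results}

Let $J$ be a countably infinite set and $H < \Sym(J)$ a closed subgroup. Let $m : J \to [0,1]$ be $H$-invariant, viewed as a measure on $J$, and let $A \subset J$. Put
\begin{equation}\label{eq.G}
G := \{h \in H \mid m(hA \bigtriangleup A) < \infty\} \; .
\end{equation}

\begin{theorem}\label{thm.main}
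For every nonempty standard Borel $H$-space $X$, there exist a full II$_1$ factor $M$ and a Borel map $X \to \cartan(M) : x \mapsto B_x$ with the following properties.
\begin{enumerate}
\item Every Cartan subalgebra of $M$ is unitarily conjugate to $B_x$ for exactly one $x \in X$.
\item The permutations of $X$ induced by automorphisms of $M$ are exactly those given by elements of $G$.
\item The following statements are equivalent.
\begin{itemize}
\item $B_x$ and $B_y$ are conjugate by an automorphism of $M$.
\item $B_x$ and $B_y$ are conjugate by a stable automorphism of $M$.
\item $y \in G \cdot x$.
\end{itemize}
\end{enumerate}
\end{theorem}

The map $\cartan(M) \to X$ given by statement 1 has a Borel graph and is therefore Borel. So unitary conjugacy is concretely classifiable, while conjugacy by an automorphism is Borel bireducible with the orbit relation of $G \actson X$. Taking $A = \emptyset$, we immediately get the following.

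\begin{theorem}\label{thm.real}
Every Borel action of a closed subgroup of $S_\infty$ on a nonempty standard Borel space is realized, as a group of permutations, by the action of $\Aut M$ on the unitary conjugacy classes of Cartan subalgebras of a full II$_1$ factor $M$.

In particular, every countable Borel equivalence relation on such a space arises as conjugacy by automorphisms on the set of all these classes. So does isomorphism of the countably infinite models of any $L_{\om_1\om}$-sentence that has such a model.
\end{theorem}

Theorem \ref{thm.real} allows $X$ to be countable, but our interest is in uncountable $X$. Taking all countable graphs as models gives the universality asked for in \cite[Remark 14]{SV12}. A suitable choice of $m$ and $A$ goes much further.

\begin{theorem}\label{thm.complete}
There exists a full II$_1$ factor $M$ such that conjugacy by an automorphism of $M$ is a complete orbit equivalence relation on $\cartan(M)$, while unitary conjugacy is concretely classifiable.
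\end{theorem}

For every II$_1$ factor, conjugacy by an automorphism is an orbit equivalence relation. So Theorem \ref{thm.complete} cannot be improved in terms of Borel reducibility.

\section{Proof of the main Theorem \ref{thm.main}}\label{sec.main}

By a \emph{graph} we mean a nonempty countable set $I$ with a symmetric relation $\perp$, called \emph{compatibility}. A vertex need not be compatible with itself. For $S \subset I$, denote by $S^\perp$ the set of vertices compatible with all elements of $S$. A \emph{clique} is a set $C$ with $C \subset C^\perp$.

Fix a graph with $I^\perp = \emptyset$. Fix a clique $I_*$ such that every vertex is compatible with all but finitely many elements of $I_*$, and a weight $\mu : I \to [0,1]$ that vanishes outside $I_*$. Put
\begin{align*}
\cC &:= \{ C \mid C \text{ is a nonempty clique}, \; C = C^{\perp\perp}, \; \mu(I \setminus C^\perp) < \infty\} \; , \\
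\cC_0 &:= \{C \in \cC \mid C = C^\perp\} \; .
\end{align*}

\subsubsection*{The II$_1$ factor of a graph}

Let $\F = \F_3(t)$ be the field of rational functions over the field with three elements, and let $E$ be the space of $3 \times 2$ matrices over $\F$. For $x,y \in E$ put $\langle x,y \rangle = x \left(\begin{smallmatrix} 0 & 1 \\ -1 & 0 \end{smallmatrix}\right) y^T \in M_3(\F)$. Let $\Xi$ be the compact group of all families $\chi = (\chi_{vw})_{v,w \in I}$ of additive maps $M_3(\F) \to \F_3$ such that $\chi_{wv}(c) = \chi_{vw}(c^T)$, and $\chi_{vw} = 0$ whenever $v \perp w$. Equip $\Xi$ with its Haar measure.

For $S \subset I$ put $V(S) = E^{(\Z^2 \times S)}$, and write $V = V(I)$. Every $\chi \in \Xi$ defines an alternating $\F_3$-bilinear form on $V$ by
$$\beta_\chi(x,y) = \sum_{s \in \Z^2} \sum_{v,w \in I} \chi_{vw}(\langle x_{s,v}, y_{s,w}\rangle) \; .$$
Suppose that $y_{s,w} \neq 0$ and $w \not\perp v$. On a suitable $\F$-line in $V(\{v\})$, the additive map $\beta_\chi(\,\cdot\,,y)$ is Haar distributed as a function of $\chi$, and hence almost surely nonzero. After discarding a null set of $\chi$, we thus have
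\begin{equation}\label{eq.perp}
V(S)^\perp = V(S^\perp) \quad\text{for all } S \subset I \; .
\end{equation}
In particular $\beta_\chi$ is nondegenerate. Put $\zeta = e^{2\pi i/3}$. Let $P_\chi$ be the twisted group von Neumann algebra generated by unitaries $(w_x)_{x \in V}$ with $w_x w_y = \zeta^{\beta_\chi(x,y)} w_{x+y}$. It is the hyperfinite II$_1$ factor. A subgroup $L < V$ gives a regular subalgebra $P_\chi(L)$ with relative commutant $P_\chi(L^\perp)$. By Popa's criterion, $P_\chi(L) \prec P_\chi(L')$ iff $L \cap L'$ has finite index in $L$.

The countable group
$$\Sigma := \Z^2 \times \SL(3,\F) \times \SL(2,\F) \times (\F^\times)^{(I)}$$
acts on $V$ by shifts, left multiplication, right multiplication and scaling of the $I$-coordinates. It acts on $\Xi$ by group automorphisms so that $\beta_{g\chi}(gx,gy) = \beta_\chi(x,y)$. Here $\Z^2 \times \SL(2,\F)$ acts trivially on $\Xi$. The dual of $\Xi$ is a direct sum of copies of $M_3(\F)$ and of the space of symmetric matrices. Its nonzero elements have infinite orbits under $(\F^\times)^{(I)}$, and also under the Zariski dense subgroup $\SL(3,\F_3[t])$ of $\SL(3,\F)$. So both groups act ergodically on $\Xi$.

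We need three more families of automorphisms of $P_\chi$.
\begin{itemize}
\item The dual action $w_x \mapsto \kappa(x) w_x$, for $\kappa \in \widehat V$.
\item The sign changes $(x_{s,v}) \mapsto (\epsilon_s x_{s,v})$, for $\epsilon \in \{\pm 1\}^{\Z^2}$.
\item Fix a nonzero $e \in E$, and for $j \in I_*$ let $a_j \in V$ be $e$ placed at $(0,j)$. For $k \subset I_*$ put
$$T_k(x) = x + \sum_{j \in k} \beta_\chi(x,a_j) a_j \; .$$
The sum is finite and the $a_j$ are mutually orthogonal, so $T_k$ preserves $\beta_\chi$. For finite $k$ the automorphism $w_x \mapsto w_{T_k x}$ is inner. Indeed, if $w_{a_j} = \zeta^N$ with $N$ integer valued, then $\zeta^{-N^2}$ implements $T_{\{j\}}$.
\end{itemize}

Let $\Gamma$ be the free group on $a,b,t_1,t_2,t_3$ and $(t_g)_{g \in \Sigma}$. Put $\Omega_0 = \widehat V \times \{\pm 1\}^{\Z^2} \times [0,1]^{I_*}$ with its product probability measure. Let $\Gamma$ act on $\Omega = \Omega_0^\Gamma$ by the Bernoulli shift. Let it act on $\Xi$ so that $t_g$ acts by $g$ and the other generators act trivially. The diagonal action on $Y = \Omega \times \Xi$ is free and ergodic. For $y = (\om,\chi)$ write $P_y = P_\chi$, and put
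$$Q = \int_Y^\oplus P_y \, dy \; , \qquad Z = \rL^\infty(Y) \; , \qquad Q(S) = \int_Y^\oplus P_y(V(S)) \, dy \; .$$
To define an action $\si$ of $\Gamma$ on $Q$, we give isomorphisms $\theta_{t,y} : P_y \to P_{ty}$ for the free generators $t$. Let $(\kappa,\epsilon,r) \in \Omega_0$ be the coordinate of $\om$ at the neutral element. Then
\begin{itemize}
\item $a$ and $b$ act by the identity, and $t_g$ acts by $w_x \mapsto w_{gx}$;
\item $t_1$ acts by $\kappa$ and $t_2$ acts by $\epsilon$;
\item $t_3$ acts by $T_k$, where $k = \{j \in I_* \mid r_j < \mu(j)\}$.
\end{itemize}
Finally put $M = Q \rtimes \Gamma$, with canonical unitaries $(u_g)_{g \in \Gamma}$. By freeness and ergodicity, $M$ is a II$_1$ factor with $Z' \cap M = Q$ and $Q' \cap M = Z$.

\begin{lemma}\label{lem.basic}
\begin{enumerate}
\item The factor $M$ is full.
\item We have $Q(S)' \cap M = Q(S^\perp)$. Also, $Q(S) \prec Q(S')$ in $M$ iff $S \subset S'$.
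\item Let $C$ be a clique. If $\mu(I \setminus C^\perp) < \infty$, then $Q(C)$ is regular in $M$. Otherwise, $T_k V(C)$ is almost surely not commensurate with $V(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
1.\ Since $\Gamma$ is not inner amenable, a bounded central sequence lies asymptotically in $Q$. Since $\langle a,b \rangle \actson \Omega$ has spectral gap, it asymptotically does not depend on $\om$. Using $t_1$ and averaging over $\kappa$, it lies asymptotically in $\rL^\infty(\Xi)$. The property (T) group $\SL(3,\F_3[t])$ acts ergodically on $\Xi$, so the sequence is trivial.

2.\ The first statement follows from \eqref{eq.perp}. Suppose that $v \in S \setminus S'$. Let $x_n$ be $e$ placed at $(s_n,v)$, where $s_n \to \infty$. For fixed $g \in \Gamma$ and large $n$, the element $\si_g(w_{x_n})$ is in every fiber a multiple of some $w_x$, with $x \neq 0$ supported at a point $(s,v)$ and $s$ at bounded distance from $s_n$. It follows that $\|E_{Q(S')}(c \, w_{x_n} c')\|_2 \to 0$ for all $c,c' \in M$.

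3.\ The algebra $Q(C)$ is regular in $Q$ and is preserved by all generators other than $t_3$. On $V(C)$ we have $T_k = T_{k \setminus C^\perp}$. If $\mu(I \setminus C^\perp) < \infty$, then $k \setminus C^\perp$ is almost surely finite. So $\si_{t_3}(Q(C))$ is unitarily conjugate to $Q(C)$ inside $Q$, and $Q(C)$ is regular in $M$.

Otherwise $k \setminus C^\perp$ is almost surely infinite. By \eqref{eq.perp}, every $a_j$ with $j \notin C^\perp$ pairs nontrivially with $V(C)$. So $(T_k - 1)V(C)$ is infinite, and it intersects $V(C)$ trivially. Hence $T_k V(C) \cap V(C)$ has infinite index in $T_k V(C)$.
\end{proof}

To control the automorphisms of $M$, we have to classify more than its Cartan subalgebras. Let $q \in Q$ be a nonzero projection. We call an abelian subalgebra $D \subset qQq$ \emph{good} if
\begin{itemize}
\item $Zq \subset D$, and $Dr \neq Zr$ for every nonzero projection $r \in D$;
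\item $D$ is regular in $qMq$ and equals the center of $D' \cap qMq$.
\end{itemize}
The first condition says that $D$ is a direct integral of diffuse algebras. The next proof uses Theorems \ref{thm.gap} and \ref{thm.dual}, which are established independently in Section \ref{sec.hyperfinite}.

\begin{proposition}\label{prop.good}
For every $C \in \cC$, the algebra $Q(C)$ is good. For every good $D$, there is a unique $C \in \cC$ with $D \sim Q(C)$.
\end{proposition}

\begin{proof}
The first statement and the uniqueness follow from Lemma \ref{lem.basic} and (I2). Let $D \subset qQq$ be good.

{\bf Step 1. We may assume that $q = 1$.} The fibers of $D$ are diffuse and $\Gamma \actson Y$ is ergodic. So every nonzero projection of $Q$ dominates $vv^*$ for some nonzero partial isometry $v \in \bigcup_g Qu_g$ with $v^*v \in D$. By maximality, there are such $v_i$ with $\sum_i v_i v_i^* = 1$. The algebra $\bigoplus_i v_i D v_i^*$ is good and $\sim D$.

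{\bf Step 2. The field $(D_y)$.} Let $v$ be a normalizing partial isometry of $D$, and write $v = \sum_g c_g u_g$ with $c_g \in Q$. For $z \in Z$ we have $vzv^* \in D$ and $(\si_g(z) - vzv^*)c_g = 0$. Let $z_g \leq vv^*$ be the largest projection of $D$ that annihilates $\si_g(z) - vzv^*$ for all $z \in Z$. Then $c_g = z_g c_g$, and by freeness the $z_g$ are mutually orthogonal. So
\begin{equation}\label{eq.pieces}
v = \sum_{g \in \Gamma} z_g v \quad\text{with } z_g \in D \text{ and } z_g v \in Qu_g \; .
\end{equation}
Hence each $Qu_g$ is the closed span of the normalizing partial isometries that it contains.

Write $D = \int^\oplus D_y \, dy$. Taking $g$ to be the neutral element, we see that almost every $D_y$ is regular in $P_y$. It is also diffuse and equal to the center of $D_y' \cap P_y$. Taking for $g$ a generator $t$, we see that $\theta_{t,y}(D_y)$ and $D_{ty}$ have corners that are conjugate by a partial isometry of $P_{ty}$. In a diffuse regular abelian subalgebra of a II$_1$ factor, any two projections of equal trace are related by a normalizing partial isometry. Cutting to trace $1/n$ and patching, we find that $\theta_{t,y}(D_y)$ and $D_{ty}$ are unitarily conjugate.

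{\bf Step 3. Reduction to a subgroup of $V$.} Fix $\chi$ outside a null set. Apply Theorem \ref{thm.gap} to $\langle a,b \rangle \actson \Omega$ and the field $\om \mapsto D_{\om,\chi}$. We find a fiber $D^\chi$ with $D_{\om,\chi} \sim D^\chi$ for almost every $\om$. The generator $t_1$ then shows that $\kappa(D^\chi) \sim D^\chi$ for almost every $\kappa \in \widehat V$. By Theorem \ref{thm.dual}, $D^\chi \sim P_\chi(L)$ for an isotropic subgroup $L < V$.

{\bf Step 4. The subgroup is a direct sum.} Using $t_2$, we get that $\epsilon L$ is commensurate with $L$ for almost every $\epsilon \in \{\pm 1\}^{\Z^2}$. Every $\epsilon$ is a product of two such elements. The function $\epsilon \mapsto [L : L \cap \epsilon L]$ is thus finite. It is also lower semicontinuous and submultiplicative, so it is bounded, by Baire's theorem and compactness.

A subgroup for which these indices are bounded over a group of automorphisms is commensurate with an invariant subgroup (Schlichting's theorem, see \cite[Theorem 3]{BL89}). As the characteristic is odd, an invariant subgroup has the form $\bigoplus_{s \in \Z^2} L_s$ with $L_s < E^{(I)}$. This subgroup is commensurate with its shifts. So adjacent $L_s$ are commensurate, and they are equal with finitely many exceptions. Since $\Z^2$ has one end, $L$ is commensurate with $W_\chi^{(\Z^2)}$ for a unique subgroup $W_\chi < E^{(I)}$. The form $\beta_\chi$ has finite rank on $W_\chi^{(\Z^2)}$, and hence vanishes there.

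{\bf Step 5. The subgroup comes from a clique.} We have $x \in W_\chi$ iff $P_\chi((\F_3 x)^{(\Z^2)}) \prec D_{\om,\chi}$ for almost every $\om$. So $\chi \mapsto W_\chi$ is measurable. The generators $t_g$ give $W_{g\chi} = gW_\chi$ for $g \in \SL(3,\F) \times \SL(2,\F) \times (\F^\times)^{(I)}$. In particular, $W_\chi$ is invariant under $\SL(2,\F)$. This group generates $M_2(\F)$ additively, so $W_\chi$ is an $\F$-subspace.

Let $F \subset I$ be finite. The random subspace $W_\chi \cap E^F$ takes countably many values and has an invariant distribution. So it almost surely has a finite orbit under $\SL(3,\F) \times \SL(2,\F) \times (\F^\times)^F$. Its stabilizer then contains a nontrivial scaling of each single coordinate. It also contains $\SL(3,\F) \times \SL(2,\F)$, which has no proper subgroup of finite index and acts irreducibly on $E$. We conclude that $W_\chi = E^{(C_\chi)}$ for a subset $C_\chi \subset I$. This subset is invariant under scaling, hence equal to a constant $C$. By \eqref{eq.perp}, $C$ is a clique. It is nonempty because the $D_y$ are diffuse.

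{\bf Step 6. End of the proof.} We now have $D_y \sim P_y(V(C))$ almost everywhere. Using $t_3$ and Lemma \ref{lem.basic}.3, we get $\mu(I \setminus C^\perp) < \infty$. We also get $D \sim Q(C)$: a sequence of unitaries witnessing the failure of an intertwining has a subsequence that witnesses this failure in almost every fiber. Applying (I1) twice gives $Q(C^{\perp\perp}) \prec D \prec Q(C)$. So $C^{\perp\perp} = C$ and $C \in \cC$.
\end{proof}

\begin{proposition}\label{prop.graph}
\begin{enumerate}
\item The algebras $Q(C)$, $C \in \cC_0$, are Cartan subalgebras of $M$. Every Cartan subalgebra of $M$ is unitarily conjugate to exactly one of them.
\item Let $h$ be an automorphism of the graph with $hI_* = I_*$ and $\sum_v |\mu(hv) - \mu(v)| < \infty$. Then there is an $\al \in \Aut M$ with $\al(Q(S)) = Q(hS)$ for all $S \subset I$.
\item Let $C_1,C_2 \in \cC_0$, and let $\al$ be a stable automorphism conjugating $Q(C_1)$ to $Q(C_2)$. Then there is an automorphism $f$ of the ordered set $(\cC,\subset)$ with $f(C_1) = C_2$. If $\al \in \Aut M$, we moreover have $\al(Q(C)) \sim Q(f(C))$ for all $C \in \cC$.
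\end{enumerate}
\end{proposition}

\begin{proof}
1.\ By Lemma \ref{lem.basic}, these algebras are Cartan and pairwise not unitarily conjugate. Let $B$ be any Cartan subalgebra. By (I4), there are projections $p \in B$, $q \in Q$, a unital $*$-homomorphism $\theta : Bp \to qQq$ and a nonzero partial isometry $v \in pMq$ with $cv = v\theta(c)$ for all $c \in Bp$. Since $B$ is maximal abelian, we may assume that $vv^* = p$.

Choose a maximal abelian subalgebra $B_0$ of $qQq$ containing $\theta(Bp)$. It contains $Zq$, so it is maximal abelian in $qMq$, and hence in $N := \theta(Bp)' \cap qMq$. Every projection of a finite von Neumann algebra is equivalent to a projection in any given maximal abelian subalgebra \cite{Ka84}. After multiplying $v$ by a partial isometry of $N$, we may thus assume that $r := v^*v \in B_0$. Then $v^*Bv = \theta(Bp)r$ is a Cartan subalgebra of $rMr$ contained in $rQr$, and is therefore good.

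So $B \sim Q(C)$ for some $C \in \cC$. By (I1), $Q(C^\perp) \prec B \prec Q(C)$. Hence $C \in \cC_0$, and (I3) applies.

2.\ By permuting coordinates, $h$ acts on $V$, $\Xi$, $\Sigma$, $\Omega_0$, $\Gamma$ and $\Omega$. This gives a trace preserving automorphism $\rho$ of $Q$ with $\rho(Q(S)) = Q(hS)$, and with $\rho \si_t \rho^{-1} = \si_{h(t)}$ for all generators $t \neq t_3$. The automorphism $\rho \si_{t_3} \rho^{-1}$ is defined like $\si_{t_3}$, with $k$ replaced by $\{j \mid r_j < \mu(h^{-1}j)\}$. By the Borel--Cantelli lemma, this set almost surely differs from $k$ by a finite set. So $\rho \si_{t_3} \rho^{-1} = \Ad c \circ \si_{t_3}$ for a unitary $c \in Q$. As $\Gamma$ is free, $\rho$ extends to $M$ by $u_{t_3} \mapsto c u_{t_3}$ and $u_t \mapsto u_{h(t)}$ for $t \neq t_3$.

3.\ Write $B_i = Q(C_i)$, and let $\al : pMp \to qMq$ map $B_1 p$ onto $B_2 q$. We are free to make $p \in B_1$ and $q = \al(p)$ smaller. We claim that we can achieve $\al(Zp) = Zq$.

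First arrange that the center valued trace of $p$ in $Q$ is constant on its support. Then $pQp$ is regular in $pMp$. By (I4) we have $\al(pQp) \prec Q$, and by (I1) we get $Z \prec \al(Zp)$. Take a $*$-homomorphism $\theta : Z \to \al(Zp)$ and a nonzero $v \in Mq$ with $zv = v\theta(z)$ for all $z \in Z$. Choose a unitary $u$ normalizing $B_2$ with $E_{B_2}(u^*v) \neq 0$. The support $r \leq q$ of this element satisfies $(u^*Zu)r \subset \al(Zp)r$. By \eqref{eq.pieces} we can make $r$ smaller so that $ur \in Qu_g$ for some $g$, and then $(u^*Zu)r = Zr$. Replacing $q$ by $r$, we have $Zq \subset \al(Zp)$. This inclusion persists when $q$ is made smaller, so the same argument for $\al^{-1}$ proves the claim.

Taking relative commutants gives $\al(pQp) = qQq$. So $\al$ maps the good subalgebras with unit below $p$ bijectively onto those with unit below $q$. For $C \in \cC$, choose a partial isometry $v \in Q$ with $0 \neq v^*v \in Q(C)$ and $vv^* \leq p$. By Proposition \ref{prop.good}, we can define $f(C) \in \cC$ by $\al(vQ(C)v^*) \sim Q(f(C))$. By Lemma \ref{lem.basic}.2 and (I2), we have $C \subset C'$ iff $f(C) \subset f(C')$. The same construction for $\al^{-1}$ gives the inverse of $f$. The remaining assertions are clear from the definition of $f$.
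\end{proof}

It remains to choose the graph. We start with a standard coding of Borel $H$-spaces.

\begin{lemma}\label{lem.code}
There are a countable $H$-set $\cA$ with open stabilizers and a countable $H$-invariant family $\cO$ of open subsets of $2^\cA$ such that $X$ is Borel isomorphic to $\bigcap \cO$ as an $H$-space.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.2.1]{BK96}, we may assume that $X$ is Polish and that the action is continuous. Let $(H_i)$ be a countable basis of open subgroups of $H$, and $(U_l)$ a countable basis of $X$. The sets $hH_iU_l$ form a countable invariant basis $\cA$ of $X$, with open stabilizers. Making all these sets clopen gives a Polish topology \cite[13.2 and 13.3]{Ke95}, for which the natural equivariant map $X \to 2^\cA$ is an embedding. Its image is therefore an intersection of open sets $O_n$.

Let $\cO$ consist of the sets $hH_iO_n$. They all contain the image. If $y \in \bigcap \cO$, then each set $\{h \mid h^{-1}y \in O_n\}$ is open and dense in $H$. By Baire's theorem some $h^{-1}y$ lies in the image, and so does $y$.
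\end{proof}

\subsubsection*{Proof of Theorem \ref{thm.main}}

\begin{proof}
Identify $X = \bigcap \cO \subset 2^\cA$. Let $I_0$ be the set of finite partial functions $\cA \to \{0,1\}$, and denote the empty function by $z$. Put $N = J \sqcup (I_0 \setminus \{z\})$. Let $I_1$ be the disjoint union of $N$ and the set of nonempty finite sequences in $N$. Choose $c : I_1 \to \{2,3,\ldots\}$ taking equal values exactly on the $H$-orbits.

The \emph{ordinary} vertices of our graph are $z$, the elements of $I_1$, a set of $c(v)$ \emph{leaves} for each $v \in I_1$, and a vertex $j^\sharp$ for each $j \in J$. Each ordinary vertex is compatible with itself. The other compatible pairs of ordinary vertices are:
\begin{itemize}
\item two elements of $I_0$ that agree on their common domain;
\item two elements of $J$;
\item a sequence and its last entry, and a sequence of length at least two and the sequence obtained by deleting its last entry;
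\item a vertex $v \in I_1$ and one of its leaves;
\item $j^\sharp$ and any ordinary vertex other than $j$.
\end{itemize}
We add two kinds of vertices that are not compatible with themselves, and thus belong to no clique.
\begin{itemize}
\item For each ordinary $w$, a vertex $\overline w$ that is incompatible with $w$ and with $z$.
\item For each $O \in \cO$, a vertex $\overline O$ that is incompatible with the elements of $I_0$ whose cylinder set is contained in $O$.
\end{itemize}
All remaining pairs involving one of these new vertices are compatible. Put $I_* = \{j^\sharp \mid j \in J\}$ and $\mu(j^\sharp) = m(j) 1_A(j)$. The standing assumptions hold, and $H$ acts on the graph. Let $M$ be the associated factor, which is full by Lemma \ref{lem.basic}.

For $y \in 2^\cA$, let $C_y$ be the clique consisting of $I_*$ and the finite restrictions of $y$. Suppose that $C = C^\perp$. Then $z \in C$, since otherwise $\overline z \in C^\perp$. So $C$ is contained in some $C_y$, and hence equal to it. Also $C_y^\perp = C_y \cup \{\overline O \mid y \notin O\}$. Therefore $\cC_0 = \{C_x \mid x \in X\}$. The map $x \mapsto B_x := Q(C_x)$ is Borel, and statement 1 follows from Proposition \ref{prop.graph}.1. By Proposition \ref{prop.graph}.2, every $h \in G$ is induced by an automorphism of $M$.

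By Proposition \ref{prop.graph}.3, statements 2 and 3 will follow from this claim: for every order automorphism $f$ of $\cC$, there is an $h \in G$ with $f(C_x) = C_{hx}$ for all $x \in X$.

Because of the vertices $\overline w$, every clique $C$ with $z \notin C$ satisfies $C = C^{\perp\perp}$. In particular, all finite nonempty cliques avoiding $z$ belong to $\cC$. On the other hand, $I_* \subset \{z\}^{\perp\perp}$. So the minimal elements of $\cC$ are the singletons of the ordinary vertices other than $z$. Hence $f$ induces an automorphism $g$ of the graph on these vertices, with $f(C) \setminus \{z\} = g(C \setminus \{z\})$ for all $C \in \cC$.

In this graph, $I_*$ is the set of vertices with exactly one nonneighbor. Once $I_*$ is removed, the leaves are the vertices of degree one. So $g$ preserves $I_1$ and the function $c$, and hence every $H$-orbit in $I_1$. By induction on the length, $g$ acts on sequences coordinatewise. On $N$ it is therefore a pointwise limit of elements of $H$. Since $H$ is closed and acts with open stabilizers, $g$ agrees on $N$ with some $h \in H$. It follows that $f(C_x) \subset C_{hx}$, and equality holds by maximality.

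Finally, a nonempty subset $S \subset J$ belongs to $\cC$ iff $m(S \cap A) < \infty$, and in that case $f(S) = hS$. Taking $S = J \setminus A$ (if it is nonempty), we get $m(A \setminus hA) < \infty$. The same holds for $h^{-1}$, so $h \in G$.
\end{proof}

\section{\boldmath Two rigidity theorems in the hyperfinite II$_1$ factor}\label{sec.hyperfinite}

In the first theorem we attach unit vectors in a fixed Hilbert space to the abelian subalgebras of the hyperfinite II$_1$ factor $R$. They are a variant of the weak compactness vectors of Ozawa and Popa \cite{OP10}. Their use is inspired by a finite dimensional argument in \cite{AKK08}, where orthonormal bases are embedded in a Hilbert space in order to exploit a spectral gap.

\begin{theorem}\label{thm.gap}
Let $\Lambda \actson \Omega$ be a p.m.p.\ action with spectral gap of a finitely generated group. Let $(A_\om)_{\om \in \Omega}$ be a measurable field of abelian subalgebras of $R$, such that $A_{g\om}$ is unitarily conjugate to $A_\om$ for all $g \in \Lambda$ and a.e.\ $\om$. Then $A_\om \prec A_{\om'}$ for almost every pair $(\om,\om')$.
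\end{theorem}

\begin{proof}
Let $R_1 \subset R_2 \subset \cdots$ be matrix algebras generating $R$, and let $\overline R$ be the conjugate algebra. Put $h_n = \sum_j e_j \ot \overline{e_j} \in R \ovt \overline R$, where $(e_j)$ is an orthonormal basis of $\rL^2(R_n)$. Then $h_n$ is positive, it commutes with $w \ot \overline w$ for all $w \in \cU(R_n)$, and
$$\tau(h_n(a \ot \overline b)) = \tau(E_{R_n}(a)E_{R_n}(b)^*) \; .$$
For abelian $A \subset R$, put $h_n(A) = E_{A \ovt \overline A}(h_n)$. Both $h_n$ and $h_n(A)$ are densities of states that restrict to the trace on each tensor factor. Let $E_m$ be the trace preserving conditional expectation onto the relative commutant of $R_m \ot \overline{R_m}$. Define the unit vectors
$$\xi_{m,n}(A) := E_m(h_n(A))^{1/2} \in \rL^2(R \ovt \overline R) \; .$$

{\bf Claim 1.} For $w \in \cU(R)$, $w_0 \in \cU(R_m)$ and $n \geq m$, we have
$$\|\xi_{m,n}(wAw^*) - \xi_{m,n}(A)\|_2^2 \leq 8\|w - w_0\|_2 \; .$$
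If the density $h$ restricts to the trace on both tensor factors, then $\|(w \ot \overline w - w_0 \ot \overline{w_0})h^{1/2}\|_2 \leq 2\|w-w_0\|_2$. So the conjugates of $h$ by these two unitaries are within $4\|w-w_0\|_2$ of each other in $\|\cdot\|_1$. Apply this to $h_n$ with $w^*,w_0^*$, and to $h_n(A)$ with $w,w_0$. We get
$$\|h_n(wAw^*) - \Ad(w_0 \ot \overline{w_0})(h_n(A))\|_1 \leq 8\|w-w_0\|_2 \; .$$
Since $E_m \circ \Ad(w_0 \ot \overline{w_0}) = E_m$, the claim follows from the Powers--St{\o}rmer inequality.

{\bf Claim 2.} If $A,B$ are abelian and $A \not\prec B$, then $\lim_n \langle \xi_{m,n}(A),\xi_{m,n}(B)\rangle = 0$ for every $m$.

Put $\eta_n = h_n(A)^{1/2}$ and $\eta_n' = h_n(B)^{1/2}$. The map $E_m$ is the average of $\Ad u$ over a finite group of unitaries of the form $u = a \ot \overline b$. Hence $\xi_{m,n}(A) = \sum_u u\eta_n u^* c_{u,n}$ for certain contractions $c_{u,n}$, and similarly for $B$. So it suffices to show that $\|\eta_n \, u\eta_n'u^*\|_1 \to 0$ for each such $u$.

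For positive unit vectors $\eta,\eta'$, H\"older's inequality applied to $\eta^{1/2}(\eta^{1/2}\eta'^{1/2})\eta'^{1/2}$ gives $\|\eta\eta'\|_1 \leq \tau(\eta\eta')^{1/2}$. Also $u\eta_n'u^* \in aBa^* \ovt \overline R$. After replacing $B$ by $aBa^*$, it thus suffices to prove that
\begin{equation}\label{eq.goal}
\|(E_B \ot \id)(\eta_n)\|_2 \to 0 \; .
\end{equation}

Fix $\eps > 0$. As the finite partition of unity $(p_i)$ in $A$ is refined, $\sum_i p_i e_B p_i$ converges to an $A$-central vector in $\rL^2(\langle R,e_B\rangle)$. This vector is zero because $A \not\prec B$. The squared norm of $\sum_i p_i e_B p_i$ equals $\sum_i \|E_B(p_i)\|_2^2$, so we can make this sum smaller than $\eps^3$. Let $q \in B$ be the largest projection on which all $E_B(p_i)$ are at most $\eps$. Then $\tau(1-q) \leq \eps$, so that
$$\|((1-q) \ot 1)(E_B \ot \id)(\eta_n)\|_2^2 \leq \eps \; .$$
Next,
$$\Bigl\|\eta_n - \sum_i (p_i \ot \overline{p_i})\eta_n\Bigr\|_2^2 = 1 - \sum_i \|E_{R_n}(p_i)\|_2^2 \to 0 \; .$$
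The vectors $(qE_B \ot \id)((p_i \ot \overline{p_i})\eta_n)$ are mutually orthogonal, because of the second tensor factor. The operator $x \mapsto qE_B(p_i x)$ on $\rL^2(R)$ has norm $\|qE_B(p_i)\|^{1/2} \leq \eps^{1/2}$. Altogether, $\limsup_n \|(E_B \ot \id)(\eta_n)\|_2^2 \leq 2\eps$. This proves \eqref{eq.goal} and Claim 2.

By spectral gap, there are a finite set $S \subset \Lambda$ and a constant $K$ such that $\|\xi - \int \xi\|^2 \leq K \sum_{s \in S} \|\xi \circ s - \xi\|^2$ for every square integrable function $\xi$ from $\Omega$ to a Hilbert space. By Claim 1 and dominated convergence, there is an $m$ such that for all $n \geq m$,
$$K \sum_{s \in S} \int_\Omega \|\xi_{m,n}(A_{s\om}) - \xi_{m,n}(A_\om)\|_2^2 \, d\om \leq \frac12 \; .$$
Hence $\iint \langle \xi_{m,n}(A_\om),\xi_{m,n}(A_{\om'})\rangle \, d\om \, d\om' \geq 1/2$ for all $n \geq m$. By Claim 2, the set of pairs with $A_\om \prec A_{\om'}$ is not negligible. It is invariant under the ergodic action of $\Lambda \times \Lambda$, so it is conull.
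\end{proof}

For the second theorem, let $V$ be a countably infinite $\F_3$-vector space with a nondegenerate alternating form. Define $P$, $w_x$, $P(L)$ and the dual action of $\widehat V$ as in Section \ref{sec.main}.

\begin{theorem}\label{thm.dual}
Let $D \subset P$ be a regular abelian subalgebra that equals the center of $D' \cap P$. Assume that $\kappa(D) \prec D$ for almost every $\kappa \in \widehat V$. Then $D \sim P(L)$ for an isotropic subgroup $L < V$.
\end{theorem}

\begin{proof}
Write $d(b) = \|b - E_D(b)\|_2$ and $\widehat b(x) = \tau(bw_x^*)$. Central sequences are understood to be bounded and central in $P$. Since $D$ is regular, $E_D$ maps central sequences to central sequences. Note also that $(D' \cap P)' \cap P = D$.

{\bf Step 1.} \emph{If $A \subset P$ is abelian, $A \prec D$ and $(b_n)$ is a central sequence in $A$, then $d(b_n) \to 0$.}

The intertwining gives a nonzero $v \in P$ and a bounded sequence $d_n \in D$ with $b_n v = vd_n$. The elements $y \in P$ with $\|y(b_n - d_n)\|_2 \to 0$ form a $\|\cdot\|_2$-closed left ideal of $P$. It contains $v$ and is invariant under conjugation by $\cU(D' \cap P)$. So it contains $y = E_D(v^*v) \neq 0$. Applying $1 - E_D$, we get $\|yc_n\|_2 \to 0$ for the central sequence $c_n = b_n - E_D(b_n)$. As $P$ is a factor, $\|yc_n\|_2^2 - \|y\|_2^2\|c_n\|_2^2 \to 0$. This proves Step 1.

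Applying Step 1 to $A = \kappa(D)$ and integrating over $\kappa$, we find for every central sequence $(b_n)$ in $D$ that
\begin{equation}\label{eq.fourier}
\sum_{x \in V} |\widehat{b_n}(x)|^2 \, d(w_x)^2 = \int_{\widehat V} d(\kappa(b_n))^2 \, d\kappa \to 0 \; .
\end{equation}

{\bf Step 2.} \emph{There is a finite subgroup $V_0 < V$ such that $d(w_x) \notin (1/4,1/2]$ for all $x \in V_0^\perp$.}

Otherwise there is a central sequence $(w_{x_n})$ with $1/4 < d(w_{x_n}) \leq 1/2$. Then $b_n = E_D(w_{x_n})$ is central and $\widehat{b_n}(x_n) = 1 - d(w_{x_n})^2 \geq 3/4$. This contradicts \eqref{eq.fourier}.

Since $d(w_{x+y}) \leq d(w_x) + d(w_y)$, the set
$$L := \{x \in V_0^\perp \mid d(w_x) \leq 1/4\}$$
is a subgroup. For $x,y \in L$ we have $\|[w_x,w_y]\|_2 \leq 1 < |\zeta - 1|$, so $L$ is isotropic. By Popa's criterion, $P(L) \prec D$.

{\bf Step 3.} \emph{We have $D \prec P(L)$.}

Take a countable group of unitaries that normalize $D$ and generate $P$. Let $\cR$ be its orbit equivalence relation on the spectrum of $D$. The left and right actions of $D$ on $\rL^2(P)$ generate a copy of $\rL^\infty(\cR)$ that commutes with the left action of $D' \cap P$. A conditional expectation of $B(\rL^2(P))$ onto $P$ therefore maps $\rL^\infty(\cR)$ into $D$, and it is equivariant for the normalizer. So $\cR$ is amenable. By \cite{CFW81}, it is an increasing union of subrelations $\cR_n$ whose classes have bounded size.

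Let $D_n \subset D$ be the algebra of $\cR_n$-invariant functions. Every bounded sequence $b_n \in D_n$ is central. Assume that $D \not\prec P(L)$. Since $D$ is a finitely generated $D_n$-module, also $D_n \not\prec P(L)$. Choose unitaries $b_n \in D_n$ with $\sum_{x \in L} |\widehat{b_n}(x)|^2 \to 0$. By centrality, the mass of $|\widehat{b_n}|^2$ outside $V_0^\perp$ tends to zero. By \eqref{eq.fourier}, so does its mass on $\{x \mid d(w_x) > 1/4\}$. This contradicts $\|b_n\|_2 = 1$.
\end{proof}

\section{Conjugacy of Cartan subalgebras can be a complete orbit equivalence relation; proof of Theorem \ref{thm.complete}}

Zielinski \cite{Zi16} proved that homeomorphism of compact subsets of the Hilbert cube is a complete orbit equivalence relation. We reduce it to the orbit relation of a group of the form \eqref{eq.G}. The construction combines a Fra\"{\i}ss\'e limit with an approximate intertwining argument. Groups of $\ell^1$ type were used in a related way for abelian Polish groups in \cite{GP03}.

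For $i \geq 0$, let $T_i$ be a tree with root $o_i$ in which all degrees are countably infinite. Denote path metrics by $\delta$. The group $H = \prod_i \Aut(T_i)$ is a closed group of permutations of the set $J$ of all oriented edges. Put $m = 2^{-i}$ on the edges of $T_i$, and let $A$ be the set of edges pointing away from the roots. Then
$$G = \Bigl\{ h \in H \;\Big|\; \sum_i 2^{-i} \delta(h_i o_i,o_i) < \infty \Bigr\} \; .$$
A \emph{system} is a sequence of pseudometrics $d_i$ on $T_0 \times \cdots \times T_i$, with values in $2^{-i}\Z$, such that
\begin{equation}\label{eq.system}
d_i((x,s),(y,t)) \leq d_{i-1}(x,y) + 2^{-i}\delta(s,t) \qquad (s,t \in T_i) \; ,
\end{equation}
where $d_{-1} = 0$. The systems form a standard Borel $H$-space $X$.

Let $\widehat T$ be the set of $x \in \prod_i T_i$ with $\sum_i 2^{-i}\delta(x_i,o_i) < \infty$. For a system $d$ and $x,y \in \widehat T$, the distances $d_i$ between the initial segments of $x$ and $y$ converge, by \eqref{eq.system}. The limit is a pseudometric on $\widehat T$, in which the sequences that are eventually equal to the roots are dense. Denote its metric completion by $\lim d$. Since $G$ preserves $\widehat T$, systems in the same $G$-orbit have isometric limits.

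Fix a nonempty compact metrizable space $K$, and let $C(K)$ be the space of real continuous functions. Fix a countable dense sublattice $\cE \subset C(K)$ that contains $0$ and is stable under adding dyadic rationals.

\begin{lemma}\label{lem.extend}
Let $(F,d)$ be a finite pseudometric space with dyadic distances, and $F' \subset F$ a nonempty subset. Let $f : F \to C(K)$ and $p : F' \to \cE$ be $1$-Lipschitz. Then $p$ has a $1$-Lipschitz extension $F \to \cE$. If $\|p-f\| < \eps$ on $F'$, the extension can be chosen with $\|p-f\| < \eps$ on $F$.
\end{lemma}

\begin{proof}
Choose $g : F \to \cE$ with $\|g-f\| < \eps$, and define the extension at $x$ as
$$\max_{y \in F'}\bigl(p(y) - d(x,y)\bigr) \;\vee\; \Bigl( \min_{y \in F'}\bigl(p(y) + d(x,y)\bigr) \wedge \min_{y \in F}\bigl(g(y) + d(x,y)\bigr) \Bigr) \; .$$
This is $1$-Lipschitz and extends $p$. The same formula with $f$ in place of $p$ and $g$ gives $f(x)$, which proves the estimate.
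\end{proof}

For a map $p$ with values in $C(K)$, let $[p]_i(x,y)$ be the smallest multiple of $2^{-i}$ that is at least $\|p(x)-p(y)\|$. This is a pseudometric. A \emph{configuration of depth $n$} consists of
\begin{itemize}
\item finite rooted trees $F_0,\ldots,F_n$, with pseudometrics $d_0,\ldots,d_n$ as in the definition of a system;
\item a $1$-Lipschitz map $p : (F_0 \times \cdots \times F_n,d_n) \to \cE$ that sends the sequence of roots to $0$.
\end{itemize}
We always continue a configuration by letting $F_i$ be a point and $d_i = [p]_i$ for $i > n$. It is then also a configuration of every larger depth. Subconfigurations are obtained by restricting all these data to rooted subtrees. There are countably many configurations up to isomorphism.

\begin{lemma}\label{lem.amalg}
Two configurations $B,C$ of depth $n$ with a common subconfiguration $F$ can be amalgamated over $F$ in a configuration of depth $n$.
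\end{lemma}

\begin{proof}
Glue the trees $B_i$ and $C_i$ along $F_i$. Denote by $\Pi_i$ the product of the glued trees up to level $i$. It contains the products $\Pi_i^B$ and $\Pi_i^C$, which intersect in $\Pi_i^F$. Inductively, let $d_i$ be the largest pseudometric on $\Pi_i$ that satisfies \eqref{eq.system} and is at most $d_i^B$ on $\Pi_i^B$ and at most $d_i^C$ on $\Pi_i^C$. Its values lie in $2^{-i}\Z$.

We claim that a real function $f$ on $\Pi_i^B \cup \Pi_i^C$ that is $1$-Lipschitz for $d_i^B$ and for $d_i^C$ is $1$-Lipschitz for $d_i$. Assume this for $i-1$, and let $\rho$ be the right hand side of \eqref{eq.system}. For each vertex $s$, the function $f(\,\cdot\,,s)$ is $1$-Lipschitz on each of $\Pi_{i-1}^B$ and $\Pi_{i-1}^C$ on which it is defined. Every $1$-Lipschitz function on $\Pi_{i-1}^B$ extends to $\Pi_{i-1}^C$ through $\Pi_{i-1}^F$. So the induction hypothesis shows that $d_{i-1}$ restricts to $d_{i-1}^B$, and likewise to $d_{i-1}^C$. Hence $f$ is $1$-Lipschitz for $\rho$ on each of the two pieces.

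If $(x,s) \in \Pi_i^B$ and $(y,t) \in \Pi_i^C$, the geodesic from $s$ to $t$ contains a vertex $r \in F_i$. Passing through $(x,r)$ and $(y,r)$, and applying the induction hypothesis to $f(\,\cdot\,,r)$, we get $|f(x,s) - f(y,t)| \leq \rho((x,s),(y,t))$. So $f$ extends to a function on $\Pi_i$ that is $1$-Lipschitz for $\rho$. The pseudometric $|f(\cdot) - f(\cdot)|$ satisfies all the bounds defining $d_i$, and the claim follows.

As we just saw, the claim implies that $d_i$ restricts to $d_i^B$ and $d_i^C$. Applied at every point of $K$, it also shows that $p^B \cup p^C$ is $1$-Lipschitz for $d_n$. Extend this map to $\Pi_n$ by Lemma \ref{lem.extend}.
\end{proof}

By repeated amalgamation we build an increasing union of configurations with the \emph{extension property}: if $F$ is a subconfiguration of the union and $B$ is a configuration containing $F$, then $B$ embeds into the union over $F$. We can always add a new leaf that duplicates the data of its neighbor. So the trees of the union have infinite degrees, and we identify them with the rooted trees $T_i$. We obtain a system $d^\cE$.

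On sequences that are eventually equal to the roots, the limit pseudometric of $d^\cE$ is $\|p(x) - p(y)\|$. Every $f \in \cE$ is a value of $p$, as one sees from the configuration of depth $0$ given by a long path with $p(k) = (f \wedge k) \vee (-k)$. Therefore
\begin{equation}\label{eq.limit}
\lim d^\cE \text{ is isometric to } C(K) \; .
\end{equation}

\begin{lemma}\label{lem.backforth}
Let $\cE,\cE'$ be two sublattices of $C(K)$ as above. Then $d^\cE$ and $d^{\cE'}$ lie in the same $G$-orbit.
\end{lemma}

\begin{proof}
A \emph{matching of depth $n$} consists of subconfigurations $F$ and $F'$ of depth $n$ of the two unions, and tree isomorphisms $\pi_i : F_i \to F_i'$ for $i \leq n$, such that
\begin{itemize}
\item the product map $\pi$ preserves $d_0,\ldots,d_n$;
\item $\delta(\pi_i o_i,o_i) \leq 1$ for all $i$;
\item $\|p - p' \circ \pi\| < 2^{-n-1}$.
\end{itemize}
The roots form a matching of depth $0$. We show that a matching of depth $n$ extends to a deeper matching whose domain contains any given finite rooted subtrees $F_i^+ \supset F_i$, $i \leq n$. Doing this alternately on both sides yields an $h \in H$ that carries $d^\cE$ to $d^{\cE'}$ and satisfies $\delta(h_i o_i,o_i) \leq 1$ for all $i$. Then $h \in G$.

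The trees $F_i^+$ determine a subconfiguration $F^+$, which has some depth $N > n$. Put $\Pi = F_0 \times \cdots \times F_n$, and define $g : \Pi \times \{0,1\} \to C(K)$ by
$$g(x,0) = p(x) \; , \qquad g(x,1) = p'(\pi x) \; .$$
Let $0 < \eps < 2^{-N-1}$. By Lemma \ref{lem.extend}, there is a map $\tilde g : \Pi \times \{0,1\} \to \cE$ that is $1$-Lipschitz for $[g]_N$, equals $g$ on $\Pi \times \{0\}$ and satisfies $\|\tilde g - g\| < \eps$. If $\eps$ is small enough, then $[\tilde g]_N = [g]_N$, and hence $[\tilde g]_i = [g]_i$ for all $i \leq N$.

Define a configuration $C$ of depth $n+1$ as follows. Up to level $n$, its trees and pseudometrics are those of $F$. At level $n+1$ its tree is the edge $\{0,1\}$, rooted at $0$, and $d_{n+1} = [g]_{n+1}$. Its map to $\cE$ is $\tilde g$. Condition \eqref{eq.system} holds because $p$ and $p' \circ \pi$ are $1$-Lipschitz for $d_n$ and are within $2^{-n-1}$ of each other. Since $F$ has depth $n$, it is a subconfiguration of $C$. By Lemma \ref{lem.amalg}, there is an amalgam $B$ of $C$ and $F^+$ over $F$ of depth $N$. Embed $B$ into the first union over $F^+$.

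Next define a configuration $B'$ of depth $N$ over $\cE'$. It has the same trees and the same pseudometrics $d_0,\ldots,d_N$ as $B$. Its roots are $\pi_i^{-1}(o_i)$ for $i \leq n$, and $1$ at level $n+1$. On $\Pi \times \{1\}$, the map $p' \circ \pi$ is $1$-Lipschitz for $d_N = [g]_N$ and within $\eps$ of $p^B$. By Lemma \ref{lem.extend}, it extends to a $1$-Lipschitz map $p^{B'}$ with values in $\cE'$ that is everywhere within $\eps$ of $p^B$.

On $\Pi \times \{1\}$ we have $d_i = [p' \circ \pi]_i$ for all $i > n$. So this part of $B'$ is a copy of $F'$, and we embed $B'$ into the second union over $F'$. The identity map from $B$ to $B'$ is the required matching of depth $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.complete}]
Fix a countable dense sublattice $\cE_0 \subset C([0,1]^\N)$ that contains $0$ and is stable under adding dyadic rationals. For a nonempty compact $K \subset [0,1]^\N$, let $\cE_K$ be its restriction to $K$. Use the elements of $\cE_0$ as names for their restrictions. Configurations are then coded by the elements of a fixed countable set. Whether a code describes a configuration, or an extension of another configuration, is determined in a Borel way by the norms $\|f|_K\|$, $f \in \cE_0$. By always making the first available choice, we obtain a Borel map $K \mapsto d^K := d^{\cE_K}$ with values in $X$.

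If $K$ and $K'$ are homeomorphic, then $d^K$ and $d^{K'}$ lie in the same $G$-orbit by Lemma \ref{lem.backforth}. Conversely, if they lie in the same $G$-orbit, then $C(K)$ and $C(K')$ are isometric by \eqref{eq.limit}. The theorems of Mazur--Ulam and Banach--Stone then show that $K$ and $K'$ are homeomorphic.

Let $M$ be the factor that Theorem \ref{thm.main} associates with $H$, $m$, $A$ and $X$. The map $K \mapsto B_{d^K}$ is a Borel reduction of homeomorphism to conjugacy by an automorphism of $M$. By \cite{Zi16}, the latter is a complete orbit equivalence relation. Unitary conjugacy is concretely classifiable by Theorem \ref{thm.main}.1.
\end{proof}

\begin{remark}
Theorem \ref{thm.complete} embeds every orbit equivalence relation into the conjugacy relation of a single factor. The exact realization in Theorem \ref{thm.main} only covers groups of the form \eqref{eq.G} and actions that extend to $H$. We do not know whether every orbit equivalence relation is Borel bireducible with the conjugacy relation of some factor. Also, our Cartan subalgebras come with $2$-cocycles, and we do not claim that they are of group measure space type.
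\end{remark}

\end{document}
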